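\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\F}{\mathbb{F}}

\title{How Much Interaction Do Walrasian Prices Need?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much interaction is needed to find equilibrium prices in a market with $m$ items that is promised to have a Walrasian equilibrium. Bidders may be asked any question about their valuations, not only demand queries.

Our main result is that two bidders with values $O(m)$ need $m^{1/2-o(1)}$ rounds, even with randomization and messages of $2^{m^{o(1)}}$ bits. An interior point method uses $O(\sqrt m\log m)$ rounds of polynomial-size messages, so the exponent is exact. The same bounds hold for minimizing the sum of two convex functions held by different parties: no protocol improves the square-root iteration count of interior point methods by a polynomial factor.

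With $n$ bidders, the lower bound is $n\cdot m^{1/2-o(1)}$ queries. In particular, the hypergraph version of bipartite perfect matching needs $n^{3/2-o(1)}$ demand queries, even when its linear programming relaxation is promised to give the right answer. For substitutes in large supply we obtain a tight bound of $\tilde\Theta(nm)$ queries.
\end{abstract}

\section{Introduction}

Nisan \cite{N19} proposed to study bipartite matching as a market: left vertices are bidders, right vertices are items, and an algorithm pays for each demand query. He showed that $O(n^{3/2})$ queries suffice. He asked whether there is a superlinear lower bound, whether few rounds of queries are enough, and whether lower bounds survive when bidders may send arbitrary messages.

These are special cases of a basic question about markets. Prices are a short certificate that an allocation is efficient \cite{NS06}, but how much interaction does it take to \emph{find} them? Whenever equilibrium prices exist, a cutting plane method finds them in $\tilde O(m)$ rounds of demand queries \cite{PW17}. The published round lower bounds that we know for markets with polynomial-size messages are at most logarithmic. We show that the answer for general valuations and two bidders is $m^{1/2\pm o(1)}$.

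\subsection{The Model}

There is a set $M$ of $m$ items, and each of $n\ge2$ bidders has a monotone valuation $v_i:2^M\to\{0,\dots,W\}$ with $v_i(\emptyset)=0$. Let $\OPT$ be the largest welfare of an allocation. For prices $p\ge0$ put
\[
u_i(p)=\max_S\,\bigl(v_i(S)-p(S)\bigr),\qquad \Lambda(p)=p(M)+\sum_i u_i(p).
\]
Always $\Lambda(p)\ge\OPT$, and $\min_p\Lambda(p)$ is the value of the configuration linear program. A \emph{Walrasian equilibrium} consists of prices and an allocation of all the items in which every bidder gets utility $u_i(p)$. Such an allocation is efficient, and an equilibrium exists exactly when $\min\Lambda=\OPT$ \cite{BM97}. We call $p$ \emph{$\epsilon$-approximate prices} if $\Lambda(p)\le\OPT+\epsilon$.

\begin{definition}
A \emph{query} names one bidder and an arbitrary function from valuations to $\{0,1\}^B$, and returns the value of that function on the bidder's valuation. In a \emph{round}, each bidder answers one query.
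\end{definition}

This is a communication model, and local computation is free. A demand query, which returns a bundle attaining $u_i(p)$, has $B=m$. A larger $B$ allows many demand queries at once. Randomized algorithms must succeed with probability $2/3$, and logarithms are to base $2$.

\subsection{Main Result: A Tight Bound on Interaction}

\begin{theorem}\label{thm:main}
There is a constant $C$ for which the following holds. Consider markets with $W=4m$ that have a Walrasian equilibrium. Every randomized algorithm that finds $\OPT$, or $\frac12$-approximate prices, or an efficient allocation, makes at least $n(R-1)$ queries, where
\[
R=\sqrt m\,\big/\,2^{\,C\sqrt{\log m\cdot\log\log(nmB)}} .
\]
In particular, it needs at least $R-1$ rounds.
\end{theorem}

\begin{theorem}\label{thm:ipm}
In markets that have an equilibrium, $\OPT$ and $\epsilon$-approximate prices can be found deterministically in $O(\sqrt{nm}\,\log(nmW/\epsilon))$ rounds, for $0<\epsilon\le\frac12$, with $B=\mathrm{poly}(n,m,\log(W/\epsilon))$.
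\end{theorem}

Theorem~\ref{thm:ipm} is a standard use of interior point methods. Together, the two theorems determine the exponent.

\begin{corollary}\label{cor:rounds}
With two bidders and polynomially bounded values, finding $\OPT$ or $\frac12$-approximate prices takes $m^{1/2\pm o(1)}$ rounds, for every message length between a fixed polynomial in $m$ and $2^{m^{o(1)}}$.
\end{corollary}

For two bidders, $\Lambda$ is a sum of two convex functions, one known to each. So the lower bound is also a statement about convex optimization.

\begin{corollary}\label{cor:convex}
Let two parties hold convex $1$-Lipschitz functions on $[0,1]^d$. Minimizing their sum to within $d^{-c}$, for a large enough constant $c$, takes $d^{1/2\pm o(1)}$ rounds in the same range of message lengths.
\end{corollary}

\vspace{0.1in}
\noindent{\bf Open Problem 1:} Can the $m^{o(1)}$ gap in Corollary~\ref{cor:rounds} be made polylogarithmic?

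\subsection{From Markets to Hypergraph Matching}

In a \emph{bipartite hypergraph}, every left vertex has a family of acceptable bundles of right vertices. A perfect matching gives each left vertex an acceptable bundle, with all these bundles disjoint. A fractional perfect matching gives each left vertex a distribution on its bundles, so that every right vertex has total weight at most $1$. A demand query returns the cheapest acceptable bundle.

When the bundles are single vertices this is the problem of \cite{N19}, and a fractional perfect matching implies an integral one. If we keep that implication as a promise, then $\tilde O(n^2)$ demand queries suffice by the cutting plane method. Here a superlinear lower bound does hold.

\begin{theorem}\label{thm:hyper}
Consider bipartite hypergraphs with $n$ left and $O(n)$ right vertices. Distinguishing those with a perfect matching from those with no fractional perfect matching takes $n^{3/2-o(1)}$ randomized demand queries. The same holds for arbitrary queries with $B\le2^{n^{o(1)}}$.
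\end{theorem}

\subsection{Substitutes}

The valuations in Theorem~\ref{thm:main} have complements. For substitutes, an equilibrium always exists, and we can determine the complexity when goods come in many units. Let $G$ be a set of $m$ goods, with $k_g\le k$ units of good $g$. A \emph{matroid valuation} is a function
\[
v(x)=\min_{S\subseteq G}\,\bigl(\rho(S)+x(G\setminus S)\bigr),\qquad x\in\mathbb Z_{\ge0}^G,
\]
where $\rho$ is integral, monotone and submodular, and $\rho(\emptyset)=0$. This is the rank function of a matroid on the individual units, so it is a gross substitutes valuation. A left vertex of a bipartite graph is the case of rank one.

\begin{theorem}\label{thm:subs}
For $n$ bidders with matroid valuations, equilibrium prices can be found with $O(nm\log m)$ demand queries, whatever the supply. Conversely, let $r_0=\min\{m,\log k\}/\log(nmB)$ exceed a suitable constant. Then every randomized algorithm that finds equilibrium prices, $\OPT$ or an efficient allocation makes $\Omega(nr_0)$ queries.
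\end{theorem}

For $k=2^{m}$, $n\le\mathrm{poly}(m)$ and answers of polynomial length, this gives $\tilde\Theta(nm)$ queries and $\tilde\Theta(m)$ rounds for finding prices.

We note what these results do not give. Theorem~\ref{thm:ipm} matches Theorem~\ref{thm:main} only for $n=m^{o(1)}$. None of our lower bounds applies to ordinary graphs, and Theorem~\ref{thm:subs} needs exponential supply to be tight.

\vspace{0.1in}
\noindent{\bf Open Problem 2:} Do two gross substitutes bidders, with one unit of each item, need $m^{\Omega(1)}$ rounds of polynomial-size messages?

\subsection{Related Work}

The study of interaction in markets began with Dobzinski, Nisan and Oren \cite{DNO14}. Its round lower bounds concern approximation, for matchings \cite{ANRW15,BO17} and for subadditive bidders \cite{A17}, and are at most logarithmic. For bipartite graphs, Blikstad et al.\ \cite{BBEMN22} gave near-linear two-party protocols, and Mehra, Mukhopadhyay and Shah \cite{MMS26} study algorithms with few rounds of demand queries. Assadi, Chen and Khanna \cite{ACK19} proved polynomial round lower bounds for minimum cut, at subquadratic communication.

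Polynomial round lower bounds are also known for oracle algorithms. They are $\tilde\Omega(d^{1/3})$ \cite{Nem94} and $\tilde\Omega(d^{1/2})$ \cite{BJLLS19} for convex minimization, $\tilde\Omega(m^{1/3})$ for matroid intersection \cite{CCK21}, and $\Omega(m/\log m)$ for submodular minimization with large values \cite{CGJS22}. These are the closest earlier results. They hide a chain inside a single function, which a party who knows the function can follow at no cost, so they do not apply to protocols. The distributed lower bounds of \cite{AS15} for many rounds restrict the operations of the parties.

We use several ideas from elsewhere: pointer chasing \cite{NW93}, graphs of polynomials as nearly disjoint sets \cite{NW94}, and, in Theorem~\ref{thm:subs}, geometrically decreasing weights as in \cite{ACK19,CGJS22}.

\subsection{Idea of the Proof}

The bidders hold the arcs of a layered graph, which contains a hidden path of length $r$. A seller, whose valuation is public, can release the items that describe any sequence of $r$ arcs. We want prices under which the seller prefers the true path to every other sequence.

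There are superpolynomially many arcs, so the sets of items that describe them must overlap. A false sequence therefore looks slightly like the truth at every step, and can collect a small gain $r$ times. To keep the total small we would need overlaps of $1/r$. This costs $r^2$ items per step, and yields only $r\approx m^{1/3}$.

Instead, we send each step to one of $r$ separate \emph{addresses}, computed from earlier nodes of the sequence at several time scales. A false sequence gains only when it is at the true address. The main point (Lemma~\ref{lem:address}) is that this happens only $r^{o(1)}$ times for each time it is caught leaving the true path, however it is steered. Overlaps of $r^{-o(1)}$ then suffice, and $m=r^{2+o(1)}$.

\section{Some Algorithms}

\subsection{An Interior Point Protocol}

\begin{proof}[Proof of Theorem~\ref{thm:ipm}]
Lowering a price from above $W$ to $W$ does not increase $\Lambda$. So we minimize $p(M)+\sum_iy_i$ subject to $(p,y_i)\in P_i$ for every $i$, where
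\[
P_i=\{(p,y):\ p\in[0,W]^m,\ u_i(p)\le y\le3W\}.
\]
Every convex body in $\mathbb R^{m+1}$ has a self-concordant barrier with parameter $O(m)$ \cite{NN94}. Bidder $i$ chooses one, $\phi_i$, for $P_i$. Then $\Phi=\sum_i\phi_i(p,y_i)$ is a barrier for the feasible region, with parameter $\nu=O(nm)$. The region has $\ell_\infty$-diameter $O(W)$, and contains the $\ell_\infty$-ball of radius $W/2$ around the point with $p_j=W/2$ and $y_i=2W$. Starting there, the short-step barrier method \cite{NN94} reaches an $\epsilon$-optimal point in $T=O(\sqrt\nu\log(nmW/\epsilon))$ Newton steps. Each step takes one round, in which the bidders report $\nabla\phi_i$ and $\nabla^2\phi_i$.

It remains to bound the precision. The method tolerates an error in each step that is a small constant in the local norm. The eigenvalues of the first Hessian are polynomially bounded above and below. Each step has local length at most $1/2$, so it changes the Hessian by a factor of at most $4$. The gradient always has dual local norm at most $\sqrt\nu$. Hence $O(T+\log(nmW/\epsilon))$ bits per reported number suffice. Finally, $\OPT$ is the integer part of the value reached.
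\end{proof}

The proof uses only that each $P_i$ is a truncated epigraph of a convex function. It therefore gives the upper bound in Corollary~\ref{cor:convex} as well.

\subsection{Cutting Planes for Substitutes}

Let bidder $i$ have the matroid valuation defined by $\rho_i$. By the polymatroid sum theorem \cite{E70},
\begin{equation}\label{eq:union}
\OPT=\min_S H(S),\qquad\text{where}\quad H(S)=\sum_i\rho_i(S)+k(G\setminus S).
\end{equation}
Now $\Lambda(p)=\sum_gk_gp_g+\sum_iu_i(p)$. For $p\in[0,1]^G$, the greedy algorithm gives $\Lambda(p)=\int_0^1H(\{g:p_g<\theta\})\,d\theta$. Since $H$ is submodular, the minimizers of $\Lambda$ on the cube form a polytope with $0/1$ vertices, and they are equilibrium prices. Supply minus total demand is a subgradient of $\Lambda$, and costs $n$ demand queries.

Jiang \cite{J22} showed that if the minimizers of a convex function on $\mathbb R^m$ form a polytope with integral vertices in a box of radius $O(1)$, then $O(m\log m)$ calls to a separation oracle find one, given exponential time. This proves the upper bound in Theorem~\ref{thm:subs}.

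\section{The Lower Bound}

\subsection{A Hidden Path}

We start with a problem that has no prices in it. Let $n$ and $t$ be even, let $\Sigma=\{0,1\}^t$, and let $N=2^{t/2}$. There are \emph{levels} $1,\dots,r$. Half of the bidders form the team of the odd levels, and the rest form the team of the even levels. For each level of his team, a bidder holds a list of $N$ \emph{arcs} $(c,c')\in\Sigma^2$, with \emph{tail} $c$ and \emph{head} $c'$.

The input is drawn as follows.
\begin{enumerate}
\item Fill all the lists with independent uniform arcs.
\item Let $c_0=0^t$, and draw $c_1,\dots,c_r\in\Sigma$ independently and uniformly.
\item For each level $j$, draw an \emph{owner} $o_j$ uniformly from its team. \emph{Plant} the arc $(c_{j-1},c_j)$ at a uniform position of his level-$j$ list, overwriting the arc there.
\end{enumerate}
The input is \emph{clean} if, for every $j$, the planted arc is the only level-$j$ arc with tail $c_{j-1}$. Let $\beta(c)$ denote the first bit of $c$.

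\begin{lemma}\label{lem:path}
There is a constant $C_0$ such that the following holds for $r\ge20$ and $t\ge C_0\log(nrB)$. The input is clean with probability at least $0.99$, and every algorithm that makes at most $nr/10$ queries outputs $\beta(c_r)$ with probability at most $0.6$.
\end{lemma}

\begin{proof}
The input fails to be clean with probability at most $rnN2^{-t}\le0.01$.

Fix a deterministic algorithm that makes $Q\le nr/10$ queries. Let $h$ consist of the path and the owners. Given $h$, the inputs of the bidders are independent. Write $\nu_i^j$ for the law of the input of bidder $i$ when only the arcs of levels at most $j$ are planted. A partial transcript $\tau$ restricts the input of each bidder $i$ to a set $X_i(\tau)$. Given $h$ and $\tau$, the next answer of bidder $i$ is distributed as his answer on an input drawn from $\nu_i^r$ conditioned on $X_i(\tau)$.

\medskip\noindent{\bf A reference process.}
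We compare this with a process that plants each arc as late as possible. It draws $h$ and keeps a counter $j$, initially $0$. When bidder $i$ is queried, it first increases $j$ by one if $j<r$ and $i=o_{j+1}$. It then answers according to $\nu_i^j$ conditioned on $X_i(\tau)$. If that set has measure zero, it gives a fixed answer.

In the reference process, given the owners, the transcript and $c_1,\dots,c_j$, the nodes $c_{j+1},\dots,c_r$ are still independent and uniform. Also, while the counter equals $j$, the owner $o_{j+1}$ affects the process only through the test $i=o_{j+1}$. So the number of queries needed to bring the counter to $r$ stochastically dominates a sum of $r$ independent uniform elements of $\{1,\dots,n/2\}$. This sum has mean at least $nr/4$ and variance at most $rn^2/48$. By Chebyshev's inequality it is at most $nr/10$ with probability at most $1/r$. The algorithm is therefore correct in the reference process with probability at most $1/2+1/r\le0.55$.

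\medskip\noindent{\bf Coupling the two processes.}
Run both with the same $h$, and couple their answers optimally as long as they agree. Let $P$ and $P'$ be their laws. They first disagree at a given query with probability at most
\begin{equation}\label{eq:couple}
\sum_{h,\tau}\min\{P(h,\tau),P'(h,\tau)\}\;\delta(h,\tau),
\end{equation}
where $\tau$ is the transcript before that query, and $\delta$ is the total variation distance between the two laws of the answer. Let $i$ be the queried bidder and $j$ the updated counter. Put $D=QB+2tr+t$, and call $(h,\tau)$ \emph{thin} if $\nu_i^j(X_i(\tau))<2^{-D}$.

Planting an arc multiplies the probability of any list by at most $2^{2t}$. So a thin pair has $P(\tau\mid h)\le\nu_i^r(X_i(\tau))\le2^{2tr-D}$. There are at most $2^{QB}$ transcripts, so thin pairs contribute at most $2^{-t}$ to \eqref{eq:couple}.

For the other pairs we use the weight $P'$. Fix the owners, $\tau$ and $c_1,\dots,c_j$; these determine whether the pair is thin. Let $J$ be the set of levels above $j$ that $i$ owns. Consecutive levels have different teams, so $i\ne o_{j+1}$ whether or not the counter was just increased. Thus the levels in $J$ are at least $j+2$, and no two of them are consecutive. It follows that under $P'$ the tuple $a=((c_{\ell-1},c_\ell))_{\ell\in J}$ is uniform.

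Draw $Y$ from $\nu_i^j$ conditioned on $X_i(\tau)$, and let $Z$ be the answer on $Y$. Choose an independent uniform position in each list of a level in $J$, and let $A$ be the tuple of arcs of $Y$ at those positions. The reference answer has the law of $Z$. The true answer has the law of $Z$ given $A=a$.

Before conditioning, the lists of the levels in $J$ are uniform. So given $Z$, their joint entropy is at least $2tN|J|-D-B$. The $N$ simultaneous cyclic shifts of any tuple of positions partition the entries of these lists. Subadditivity of entropy, averaged over the positions, therefore gives
\[
H(A\mid Z)\ge2t|J|-(D+B)/N .
\]
By Pinsker's inequality, $(A,Z)$ is within distance $\eta=\sqrt{(D+B)/N}$ of the pair in which $A$ is uniform and independent of $Z$. In particular, $A$ is within $\eta$ of uniform. By the triangle inequality, the average of $\delta$ over a uniform $a$ is at most $2\eta$.

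Altogether, the two processes disagree with probability at most $Q(2^{-t}+2\eta)$. This is below $0.05$ when $C_0$ is large.
\end{proof}

\subsection{Addresses}

Let $K$ be a prime and let $r=K^L$. For $0\le\ell\le L$, divide the levels into \emph{windows of order $\ell$}. These are the intervals $\{s+1,\dots,s+K^\ell\}$ with $K^\ell\mid s$, and we say that such a window \emph{starts at} $s$. A window of order $\ell\ge1$ consists of $K$ windows of order $\ell-1$, which we index by $\F_K$. For $c\in\Sigma$, let $g_c$ be the polynomial over $\F_K$ whose coefficients are the bits of $c$. If $c\ne c'$, then $g_c$ and $g_{c'}$ agree at fewer than $t$ points.

A \emph{sequence} is any $d=(d_0,\dots,d_r)\in\Sigma^{r+1}$ with $d_0=c_0$.

\begin{definition}
The \emph{address} $\alpha_j(d)\in\F_K^L$ of a sequence $d$ at level $j$ has $\ell$-th coordinate $g_{d_s}(e)$. Here $s$ is the start of the window of order $\ell$ that contains $j$, and $e$ is the index in it of the window of order $\ell-1$ that contains $j$.
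\end{definition}

Note that $\alpha_j(d)$ depends only on $d_0,\dots,d_{j-1}$. We compare $d$ with the true path $c=(c_0,\dots,c_r)$. Level $j$ is \emph{near} if $\alpha_j(d)=\alpha_j(c)$. A near level is a \emph{departure} if $d_{j-1}=c_{j-1}$ and $d_j\ne c_j$. It is a \emph{stray} if $d_{j-1}\ne c_{j-1}$.

\begin{lemma}\label{lem:address}
Every sequence $d\ne c$ has at least one departure, and it has at most $4Kt^L$ times as many strays as departures.
\end{lemma}

\begin{proof}
We first show, by induction on $\ell$, that a window of order $\ell$ with no departures has at most $t^\ell$ strays. This is clear for $\ell=0$. Let $\ell\ge1$, and let the window start at $s$. Within the window, the coordinates above $\ell$ of both addresses are constant. If they differ, then no level is near and we are done. So suppose that they agree.

If $d_s\ne c_s$, then the $\ell$-th coordinates agree in fewer than $t$ of the subwindows. Only these subwindows can contain strays, and by induction each contains at most $t^{\ell-1}$.

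If $d_s=c_s$, we claim that $d$ follows $c$ through the whole window. At a level $j$ of the window, the first $\ell$ coordinates of the address depend only on $d_s,\dots,d_{j-1}$. If these agree with $c$, then $j$ is near. Since $j$ is not a departure, $d_j=c_j$. So in this case there are no strays, and the induction is complete.

Every interval of levels is a disjoint union of windows, at most $2K$ of each order. Hence an interval with no departures has at most $2K\sum_{\ell\le L}t^\ell\le4Kt^L$ strays. The first $j$ with $d_j\ne c_j$ is a departure, and no stray comes before it. Now charge each stray to the last departure before it.
\end{proof}

\subsection{The Market}

Let $q$ be a prime between $40Kt^{L+1}$ and $80Kt^{L+1}$, and put $\kappa=2t/q\le1/(20Kt^L)$. For a bit string $w$, let $\gamma(w)\subseteq\F_q^2$ be the graph of the polynomial over $\F_q$ whose coefficients are the bits of $w$. It has $q$ points. Two different strings of the same length, at most $2t$, have graphs that share at most $\kappa q$ points.

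\medskip\noindent{\bf Items.}
For each level $j$ and each address $\alpha\in\F_K^L$ there are two copies of $\F_q^2$, the \emph{tail grid} and the \emph{arc grid}. The set $M$ of their points is the set of items, so $|M|=2r^2q^2$. The bundle $b(j,\alpha,x,x')$ of an arc $(x,x')$ consists of $\gamma(x)$ in the tail grid of $(j,\alpha)$ and $\gamma(xx')$ in its arc grid. It has $2q$ items.

\medskip\noindent{\bf Bidders.}
Call $b(j,\alpha,x,x')$ \emph{acceptable} to bidder $i$ if $(x,x')$ is in his level-$j$ list. The address $\alpha$ may be arbitrary. His value for a set $S$ is $2q$ times the number of levels at which $S$ contains an acceptable bundle.

\medskip\noindent{\bf The seller.}
For a sequence $d$, let
\[
T(d)=M\setminus\bigcup_j b\bigl(j,\alpha_j(d),d_{j-1},d_j\bigr).
\]
The seller's value for $S$ is the largest of the numbers $2|M|+\beta(d_r)$ over sequences $d$ with $T(d)\subseteq S$, and is $0$ if there is no such sequence. This valuation does not depend on the input.

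\begin{lemma}\label{lem:prices}
For every clean input there are prices $p\in[0,2]^M$ such that:
\begin{enumerate}
\item Every acceptable bundle costs at least $2q$.
\item The true bundles $b(j,\alpha_j(c),c_{j-1},c_j)$ cost exactly $2q$.
\item $p(T(d))\ge p(T(c))+1$ for every sequence $d\ne c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with price $1$ on every item. At each level $j$, make three changes at the true address $\alpha_j(c)$:
\begin{itemize}
\item add $\kappa/q$ to every item of both grids;
\item add $2(1-\kappa)/q$ to the items of $\gamma(c_{j-1}c_j)$ in the arc grid;
\item subtract $2/q$ from the items of $\gamma(c_{j-1})$ in the tail grid.
\end{itemize}
Write the price of $b(j,\alpha,x,x')$ as $2q+\psi$. At any other address, $\psi=0$. At the true address,
\[
\psi=2\bigl(\kappa+(1-\kappa)\mu-\lambda\bigr),\qquad
\lambda=\frac{|\gamma(x)\cap\gamma(c_{j-1})|}{q},\qquad
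\mu=\frac{|\gamma(xx')\cap\gamma(c_{j-1}c_j)|}{q}.
\]
There are three cases.
\begin{itemize}
\item The true arc has $\lambda=\mu=1$, so $\psi=0$.
\item An arc with a wrong tail has $\lambda,\mu\le\kappa$, so $0\le\psi\le4\kappa$.
\item An arc with the true tail and a wrong head has $\lambda=1$ and $\mu\le\kappa$, so $\psi\le4\kappa-2$.
\end{itemize}
In a clean input no list contains an arc of the third kind. This proves the first two claims.

For the third, $p(T(c))-p(T(d))$ is the sum of $\psi$ over the $r$ bundles of $d$. Each stray contributes at most $4\kappa$, each departure contributes at most $4\kappa-2$, and the other levels contribute $0$. If there are $z$ departures, then by Lemma~\ref{lem:address} we have $z\ge1$, and the sum is at most
\[
z\,\bigl(16\kappa Kt^L+4\kappa-2\bigr)\le z\,\bigl(20\kappa Kt^L-2\bigr)\le-1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:equilibrium}
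For every clean input the market has a Walrasian equilibrium, and
\[
\OPT=2|M|+2qr+\beta(c_r).
\]
\end{lemma}

\begin{proof}
Give $T(c)$ to the seller, give the true bundle of level $j$ to $o_j$, and use the prices of Lemma~\ref{lem:prices}. All items are allocated. Different levels use different items, so by the first claim no bidder can get positive utility. By the second claim, each bidder gets utility $0$. The seller's utility for $T(c)$ is nonnegative, since all prices are at most $2$. Any other $T(d)$ is worth at most $1$ more to him, and by the third claim it costs at least $1$ more. So this is an equilibrium, and its welfare is as stated.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Merge the seller with bidder $1$: the merged bidder values $S$ by the best way of splitting it between the two. His utility is at most the sum of their best utilities, so the equilibrium and $\OPT$ are unchanged. All values are at most $4|M|$. If $n$ is odd, one bidder gets the zero valuation. Spare items are worthless to everyone.

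From an efficient allocation we can compute $\OPT$ with $n$ more queries, by asking for the values of the bundles. From $\frac12$-approximate prices we can do the same, by asking for each $u_i(p)$ to within $1/(5n)$. These answers have $O(\log(nm))$ bits, and we increase $B$ by this amount. By Lemma~\ref{lem:equilibrium}, $\OPT$ reveals $\beta(c_r)$ on every clean input. A query to a valuation is a query to the lists of the same bidder. Since $0.99\cdot\frac23>0.6$, Lemma~\ref{lem:path} shows that the algorithm makes at least $nr/20-n$ queries, provided that $r\ge20$.

It remains to choose the parameters. Let $t=\Theta(\log(nmB))$ be even and large enough for Lemma~\ref{lem:path} for all $r\le m$. Put $\Delta=2^{\sqrt{\log m\cdot\log t}}$, and let $K$ be a prime between $\Delta$ and $2\Delta$. Let $L$ be the largest integer such that
\[
2K^{2L}\,(80Kt^{L+1})^2\le m .
\]
Then $|M|\le m$. We may assume that $R>1$, as there is nothing to prove otherwise. For large $C$ this implies that $L\ge1$ and $t\le m$, and hence $t\le\Delta$. Also $L\le\log m/\log\Delta$, so $t^L\le\Delta$. By the maximality of $L$,
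\[
r=K^L=\Omega\!\left(\frac{\sqrt m}{K^2t^{L+2}}\right)=\Omega\!\left(\frac{\sqrt m}{\Delta^5}\right).
\]
For large $C$ this gives $r\ge20R$, which completes the proof.
\end{proof}

The lower bound in Corollary~\ref{cor:convex} follows by taking the functions $u_1(p)+p(M)$ and $u_2(p)$ on $[0,4m]^m$. Both are convex and $O(\sqrt m)$-Lipschitz, so after rescaling, the required accuracy is inverse polynomial.

\subsection{Hypergraph Matching}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Use the construction above with $n$ bidders and $m=n$, so that $r=n^{1/2-o(1)}$. The left vertices are the bidders and the seller. Add $n-r$ spare right vertices. Each bidder accepts any one of his acceptable bundles, or any single spare vertex. The seller accepts the bundles $T(d)$ with $\beta(d_r)=1$.

Since $2r^2q^2\le n$, the owners are all different except with probability at most $r^2/n<0.01$. Suppose that they are different and that the input is clean.

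If $\beta(c_r)=1$, there is a perfect matching: the seller takes $T(c)$, the owners take the true bundles, and the other bidders take the spare vertices.

If $\beta(c_r)=0$, suppose that there is a fractional perfect matching, and price it by Lemma~\ref{lem:prices}, with the spare vertices free. The spare vertices absorb weight at most $n-r$. So the bidders put total weight at least $r$ on acceptable bundles, at a cost of at least $2qr$. The seller cannot use $T(c)$, so he pays at least $p(T(c))+1$. The total is at least $p(M)+1$. This is impossible, since every item has weight at most $1$.

An algorithm for the promise problem therefore finds $\beta(c_r)$ with probability at least $0.98\cdot\frac23>0.6$. By Lemma~\ref{lem:path} it makes more than $nr/10=n^{3/2-o(1)}$ queries.
\end{proof}

\subsection{Substitutes}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:subs}]
We embed the same hidden path in the function $H$ of \eqref{eq:union}. As before, we may assume that $n$ is even. For $0\le j\le r$ there is a set of goods $G_j=\{j\}\times[t]\times\{0,1\}$. A node $x\in\Sigma$ is encoded by $\langle x\rangle_j=\{(j,b,x_b):b\in[t]\}$.

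For a bidder $i$, a good $g\in G_j$ with $j\ge1$, and a set $X\subseteq G_{j-1}$, define $\varphi_{i,g}(X)$ as follows. It is $-1$ if $|X|<t$ and $+1$ if $|X|>t$. If $X=\langle x\rangle_{j-1}$ and bidder $i$ has exactly one level-$j$ arc $(x,x')$ with tail $x$, it is $+1$ for $g\in\langle x'\rangle_j$ and $-1$ for the other goods. In all remaining cases it is $0$. This function is monotone in $X$. Put
\[
h_{i,j}(S)=2t\,|X|\,(2t-|X|)-\sum_{g\in S\cap G_j}\varphi_{i,g}(X),\qquad\text{where } X=S\cap G_{j-1}.
\]
To see that $h_{i,j}$ is submodular, consider its second difference with respect to two goods. If both are in $G_j$, it is zero. If one is in $G_j$ and the other in $G_{j-1}$, it is nonpositive by monotonicity. If both are in $G_{j-1}$, the first term contributes $-4t$, and the sum contributes at most $2\cdot2t$. Moreover, adding or removing a good of $G_{j-1}$ changes $h_{i,j}$ by at most $8t^2$.

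Let $\Gamma=10nt^2$ and $w_j=\Gamma^{r+1-j}$, and define
\[
\rho_i(S)=w_0|S|+\sum_{j=1}^rw_j\,h_{i,j}(S).
\]
The sum has marginals of absolute value at most $w_0$, so $\rho_i$ is monotone and defines a matroid valuation. Every good has supply $nw_0$, with three exceptions. The goods of $\langle c_0\rangle_0$ have $w_0$ more units, the other goods of $G_0$ have $w_0$ fewer, and the good $g^*=(r,1,1)$ has one more. All supplies are at most $\Gamma^{r+2}$. Up to a known constant,
\[
H(S)=w_0\,\bigl|(S\cap G_0)\,\triangle\,\langle c_0\rangle_0\bigr|+\sum_{j=1}^rw_j\sum_ih_{i,j}(S)-\mathbf 1[g^*\in S].
\]

For a clean input, we claim that the only minimizer is $S^*=\bigcup_j\langle c_j\rangle_j$. Let $S\ne S^*$, and let $G_j$ be the first block in which they differ. Correct one good of $G_j$. This lowers the term of weight $w_j$ by exactly $w_j$: for $j\ge1$, only the owner $o_j$ has an arc with tail $c_{j-1}$. The remaining terms increase by at most $0.8\,w_j+1<w_j$. So $S$ is not a minimizer.

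At $S^*$ we have $\sum_ih_{i,j}=2nt^3-t$ for every $j$. So $\OPT$ is a known constant minus $\beta(c_r)$. As before, equilibrium prices or an efficient allocation give $\OPT$ after $n$ more queries, whose answers have $\mathrm{poly}(n,m)$ bits.

Take $t=\Theta(\log(nmB))$, and take $r$ as large as possible subject to $2t(r+1)\le m$ and $\Gamma^{r+2}\le k$. Then $r=\Omega(r_0)$, and Lemma~\ref{lem:path} gives the bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANRW15} N.~Alon, N.~Nisan, R.~Raz, and O.~Weinstein. Welfare maximization with limited interaction. In \emph{FOCS}, 2015.

\bibitem{AS15} Y.~Arjevani and O.~Shamir. Communication complexity of distributed convex learning and optimization. In \emph{NIPS}, 2015.

\bibitem{A17} S.~Assadi. Combinatorial auctions do need modest interaction. In \emph{EC}, 2017.

\bibitem{ACK19} S.~Assadi, Y.~Chen, and S.~Khanna. Polynomial pass lower bounds for graph streaming algorithms. In \emph{STOC}, 2019.

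\bibitem{BM97} S.~Bikhchandani and J.~W. Mamer. Competitive equilibrium in an exchange economy with indivisibilities. \emph{Journal of Economic Theory}, 74(2), 1997.

\bibitem{BBEMN22} J.~Blikstad, J.~van~den Brand, Y.~Efron, S.~Mukhopadhyay, and D.~Nanongkai. Nearly optimal communication and query complexity of bipartite matching. In \emph{FOCS}, 2022.

\bibitem{BO17} M.~Braverman and R.~Oshman. A rounds vs.\ communication tradeoff for multi-party set disjointness. In \emph{FOCS}, 2017.

\bibitem{BJLLS19} S.~Bubeck, Q.~Jiang, Y.~T. Lee, Y.~Li, and A.~Sidford. Complexity of highly parallel non-smooth convex optimization. In \emph{NeurIPS}, 2019.

\bibitem{CCK21} D.~Chakrabarty, Y.~Chen, and S.~Khanna. A polynomial lower bound on the number of rounds for parallel submodular function minimization and matroid intersection. arXiv:2111.07474, 2021.

\bibitem{CGJS22} D.~Chakrabarty, A.~Graur, H.~Jiang, and A.~Sidford. Improved lower bounds for submodular function minimization. In \emph{FOCS}, 2022.

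\bibitem{DNO14} S.~Dobzinski, N.~Nisan, and S.~Oren. Economic efficiency requires interaction. In \emph{STOC}, 2014.

\bibitem{E70} J.~Edmonds. Submodular functions, matroids, and certain polyhedra. In \emph{Combinatorial Structures and Their Applications}, 1970.

\bibitem{J22} H.~Jiang. Minimizing convex functions with rational minimizers. \emph{Journal of the ACM}, 70(1), 2022.

\bibitem{MMS26} S.~Mehra, S.~Mukhopadhyay, and V.~Shah. Bipartite matching with few rounds of demand queries. arXiv:2610.18777, 2026.

\bibitem{Nem94} A.~Nemirovski. On parallel complexity of nonsmooth convex optimization. \emph{Journal of Complexity}, 10(4), 1994.

\bibitem{NN94} Y.~Nesterov and A.~Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.

\bibitem{N19} N.~Nisan. The demand query model for bipartite matching. arXiv:1906.04213, 2019.

\bibitem{NS06} N.~Nisan and I.~Segal. The communication requirements of efficient allocations and supporting prices. \emph{Journal of Economic Theory}, 129(1), 2006.

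\bibitem{NW93} N.~Nisan and A.~Wigderson. Rounds in communication complexity revisited. \emph{SIAM Journal on Computing}, 22(1), 1993.

\bibitem{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{Journal of Computer and System Sciences}, 49(2), 1994.

\bibitem{PW17} R.~Paes~Leme and S.~C. Wong. Computing Walrasian equilibria: fast algorithms and structural properties. In \emph{SODA}, 2017.

\end{thebibliography}

\end{document}
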